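\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\bd}{\mathbf d}
\newcommand{\Sch}{\mathbb S}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Mat}{\operatorname{Mat}}

\begin{document}

\title[Truncated modules and Hilbert's fourteenth problem]{Truncated modules for current algebras: classical decompositions and Hilbert's fourteenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quotients of local Weyl modules for $\mathfrak{sl}_{n+1}[t]$ in which each root is truncated at its own degree. Barth and Kus decomposed those which are graded limits of prime objects in the Hernandez--Leclerc category by counting lattice points, and raised the problem of a combinatorial description in general. We answer this problem in the negative. The Hilbert function of the invariants of any square-zero linear action of a vector group over $\Q$ occurs as the multiplicity of the trivial module. As a consequence the multiplicities are not piecewise quasi-polynomial, and deciding whether they vanish is $\mathsf{PSPACE}$-complete. Thus no finite family of rational polytopes describes them, and no positive combinatorial rule does unless $\mathsf{NP}=\mathsf{PSPACE}$. The proof passes through groups generated by root subgroups and also disproves the Popov--Pommerening conjecture: we exhibit a commutative unipotent subgroup of $SL_{16}$, normalized by a maximal torus, with a non-finitely generated ring of invariants.
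\end{abstract}

\maketitle

\section{Introduction}

Finite-dimensional irreducible representations of quantum affine algebras are classified by Drinfeld polynomials \cite{CP95}, but positive formulas for their classical decompositions are known only for special families. One way to obtain such a formula is to pass to the graded limit, find its defining relations over the current algebra, and count the solutions of the dual relations. For tensor products of Kirillov--Reshetikhin modules this leads to the fermionic formula \cite{AK07,N17}. Barth and Kus \cite{BK} did the same for the prime objects of the Hernandez--Leclerc category \cite{HL10}, starting from the presentation in \cite{BCM}. They expressed the graded multiplicities as numbers of lattice points in explicit polytopes.

The setting of \cite{BK} is much wider than this application. Let $\g=\mathfrak{sl}_{n+1}$. To a dominant weight $\lambda$ and a tuple $\bxi=(\xi_\alpha)$ of non-negative integers indexed by the positive roots, they attach the quotient $M_{\bxi,\lambda}$ of the local Weyl module by the relations $(x^-_\alpha\otimes t^{\xi_\alpha})v=0$. They realize the multiplicity spaces of all these modules as spaces of symmetric Laurent polynomials, and raise the problem of a combinatorial parametrization for arbitrary $(\bxi,\lambda)$. Constant tuples give the truncated Weyl modules, which are related to Littlewood--Richardson coefficients; see \cite{BK2,FMM,KR23,KL} for results on them. The results known to us for special $\bxi$ all point towards a positive answer.

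We show that the answer is negative, already for the multiplicity of the trivial module and for tuples in which every $\xi_\alpha$ equals $\operatorname{ht}\alpha$ or $\operatorname{ht}\alpha+1$. Our main result (Theorem~\ref{univ}) realizes the Hilbert function of any ring of invariants from a large class as $\dim M_{\bxi,\lambda}^{\g}$, with $\lambda$ depending linearly on the degree. The class contains the Cox rings of all blow-ups of projective spaces at spanning sets of rational points. We draw two conclusions. First, the multiplicities are not piecewise quasi-polynomial; along a suitable arithmetic progression of weights they even grow like a rational multiple of $\pi^4N^5$ (Theorem~\ref{nopoly}). Second, deciding whether $M_{\bxi,\lambda}^\g\neq0$ is $\mathsf{PSPACE}$-complete (Theorem~\ref{pspace}). The first conclusion excludes polytopes of fixed dimension. The second excludes, under a standard hypothesis of complexity theory, sums over multipartitions as in \cite{BK}, tableau rules and alternating formulas.

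The first step of the proof identifies certain multiplicities with dimensions of invariants of arbitrary sets of root vectors (Theorem~\ref{roots}). This connects the problem with a conjecture of Popov and Pommerening from the late 1970s. The conjecture asserts that Hilbert's fourteenth problem has a positive answer for observable, in particular unipotent, subgroups of a reductive group $G$ which are normalized by a maximal torus: their invariants on any affine $G$-variety should be finitely generated. It holds for unipotent radicals of parabolic subgroups \cite{Gr83} and for several other classes \cite{Be18,Po81,Ta89}; see \cite{Gr97} for background. We disprove it (Theorem~\ref{PP}). We know of no earlier counterexample.

Several ideas are borrowed. Realizing dual Weyl modules as functions on a current group is standard; see \cite{FKM,FM}. The rings into which we reduce are those of Nagata \cite{Na59} and Mukai \cite{Mu04}, and elliptic fibrations were used to study them over $\Q$ by Totaro \cite{To08}. The passage between vectors and hyperplanes in Section~\ref{grass} is the castling transform of \cite{SK}. Membership in homogeneous ideals is known to be $\mathsf{PSPACE}$-complete \cite{Ma97}, and the use of complexity classes to exclude combinatorial rules follows \cite{IPP}.

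\textit{Organization of the paper:} Section~\ref{s2} fixes notation and recalls Nagata's rings, and Section~\ref{s3} states the results. In Section~\ref{s4} we relate truncated modules to invariants of root vectors. Section~\ref{s5} contains the counterexample to the Popov--Pommerening conjecture. We prove the main theorem in Section~\ref{s6} and apply it to growth and complexity in Section~\ref{s7}.

\section{Truncated modules and rings of invariants}\label{s2}

\subsection{}
We write $\Z_+$ for the non-negative integers and $E_{ij}$ for matrix units. For $\g=\mathfrak{sl}_{n+1}$ the indices run from $0$ to $n$. The positive roots are $\epsilon_i-\epsilon_j$ with $i<j$, of height $j-i$, and we write $\xi_{i,j}$ for the corresponding entry of $\bxi$. Dominant weights are represented by partitions $\lambda=(\lambda_0\geq\dots\geq\lambda_n)$. The irreducible module is $V(\lambda)=\Sch_\lambda(\C^{n+1})$, where $\Sch_\lambda$ is the Schur functor.

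The graded $\g[t]$-module $M_{\bxi,\lambda}$ is generated by a vector $v$ of degree zero subject to
\begin{gather*}
\mathfrak n^+[t]v=0,\qquad (h\otimes t^s)v=\delta_{s,0}\lambda(h)v,\qquad E_{i+1,i}^{\lambda_i-\lambda_{i+1}+1}v=0,\\
(E_{ji}\otimes t^{\xi_{i,j}})v=0\qquad(i<j).
\end{gather*}
The first line defines the local Weyl module, which is finite-dimensional \cite{CP01}. For a graded module $M$ put $[M:V(\nu)]_q=\sum_p[M[p]:V(\nu)]\,q^p$. Its value at $q=1$ is $[M:V(\nu)]$.

\subsection{}
Let $\Gamma$ be any set of pairs $(i,j)$ with $1\leq i<j\leq k$. A vector in a $\mathfrak{gl}_k$-module is called \emph{$\Gamma$-invariant} if it is annihilated by all $E_{ij}$ with $(i,j)\in\Gamma$. For a partition $\kappa$ and $\eta\in\Z_+^k$, let $m_\Gamma(\kappa,\eta)$ be the dimension of the space of $\Gamma$-invariant vectors of weight $\eta$ in $\Sch_\kappa(\C^k)$.

\subsection{}\label{vect}
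Let $J_1,\dots,J_r,I_1,\dots,I_r$ be disjoint non-empty finite sets. Let $\C[x,y]$ be the polynomial ring in variables $x_j$ $(j\in\bigsqcup J_a)$ and $y_i$ $(i\in\bigsqcup I_a)$. An element $u\in\bigoplus_a\C^{J_a\times I_a}$ acts on it by the derivation
$$u\cdot x_j=0,\qquad u\cdot y_i=\sum_{j\in J_a}u_{ji}x_j\quad(i\in I_a).$$
For a subspace $S$ of such elements, the common kernel $\C[x,y]^S$ is the ring of invariants of the vector group $S$. We say that a polynomial has degree $(\bd,e)$ if it has degree $d_a$ in the variables indexed by $J_a\cup I_a$, for each $a$, and total degree $e$ in the variables $y_i$. Non-zero polynomials of this degree exist exactly when
\begin{equation}\label{range}
\bd\in\Z_+^r,\qquad 0\leq e\leq|\bd|=d_1+\dots+d_r.
\end{equation}
Let $h_S(\bd,e)$ be the dimension of the component of $\C[x,y]^S$ of degree $(\bd,e)$.

\subsection{}\label{nagata}
Let $c\geq3$ and let $p_1,\dots,p_r$ span $\C^c$ and represent distinct points of $\mathbb P^{c-1}$. Take $r$ blocks, each with one pair of variables $x_s,y_s$, and let $S=\{u\in\C^r:\sum u_sp_s=0\}$. We call $\C[x,y]^S$ the \emph{Nagata ring} of the points. The invariants of degree $(\bd,e)$ in $\C[x^{\pm1},y]$ are the elements $x^{\bd}F(\sum_sp_sy_s/x_s)$, where $F$ is a form of degree $e$. Such an element is regular along $x_s=0$ if and only if $\operatorname{mult}_{p_s}F\geq e-d_s$. Hence
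\begin{equation}\label{cox}
h_S(\bd,e)=h^0\Big(X,\ eH-\sum_s(e-d_s)E_s\Big),
\end{equation}
where $X$ is the blow-up of the points, $H$ is the hyperplane class and the $E_s$ are the exceptional divisors. We use the following known results.

\begin{thm}\label{known}
Suppose that the points are very general.
\begin{enumerate}
\item \textup{(Mukai \cite{Mu04})} If $r>c$ and $\frac1c+\frac1{r-c}\leq\frac12$, then the Nagata ring is not finitely generated.
\item \textup{(Nagata \cite{Na60})} If $c=3$ and $r=9$, then $X$ contains infinitely many $(-1)$-curves.\hfill\qed
\end{enumerate}
\end{thm}

\subsection{}
We make precise what is meant by a combinatorial description. A function on a subset of a lattice is \emph{piecewise quasi-polynomial} if its domain is a finite union of sets on each of which it agrees with a polynomial, each set being the intersection of a rational polyhedron with a coset of a sublattice. The number of lattice points in a polytope $\{z:Az\leq Bw+b\}$, with $A,B,b$ rational, is such a function of $w$; see \cite{Wo15}. The class is closed under sums, differences, restriction to rational polyhedra and integral affine substitutions.

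More generally, a \emph{positive rule} for a function is a description of its values as numbers of objects of polynomial size which can be recognized in polynomial time. This says that the function lies in $\#\mathsf P$. A \emph{signed rule} is a difference of two positive rules. All inputs are written in unary, so the sizes may be polynomial in the rank and in the entries of $\bxi$, $\lambda$ and $\nu$. The formula of \cite{BK} and the fermionic formula are positive rules.

\section{The main results}\label{s3}

\subsection{}
Our main theorem is the following.

\begin{thm}\label{univ}
Let $S$ be a subspace as in Section~\ref{vect} which is defined over $\Q$. There exist a rank $n$, a tuple $\bxi$ with $\xi_\alpha\in\{\operatorname{ht}\alpha,\operatorname{ht}\alpha+1\}$ for all $\alpha$, and linear maps $\lambda(\bd,e)$ and $p(\bd,e)$ such that, for all $(\bd,e)$ as in \eqref{range}, the weight $\lambda(\bd,e)$ is dominant and
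$$[M_{\bxi,\lambda(\bd,e)}:V(0)]_q=h_S(\bd,e)\,q^{p(\bd,e)}.$$
If $S$ is given by a spanning set of integer matrices, then these data can be computed in polynomial time and the linear maps have polynomially bounded coefficients.
\end{thm}

\begin{rem}
Such tuples are normalized in the sense of \cite{BK}. If $\xi_\alpha=\operatorname{ht}\alpha$ for all $\alpha$, then $M_{\bxi,\lambda}$ is a fusion product of Kirillov--Reshetikhin modules by \cite{N17}. So the theorem only raises some truncations by one, starting from a case governed by the fermionic formula.
\end{rem}

\subsection{}
The next two theorems give the negative answer to the problem of \cite{BK}.

\begin{thm}\label{nopoly}
\begin{enumerate}
\item For every $n\geq189$ there is a tuple $\bxi$ such that the function $(\lambda,\nu)\mapsto[M_{\bxi,\lambda}:V(\nu)]$ is not piecewise quasi-polynomial.
\item There exist $n$, $\bxi$ and dominant weights $\lambda,\mu$ such that
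$$\dim M_{\bxi,\lambda+N\mu}^{\g}\sim\frac{2\pi^4}{10935}\,N^5\qquad(N\to\infty).$$
\end{enumerate}
\end{thm}

\begin{thm}\label{pspace}
Given $n$, $\bxi$ and $\lambda$ in unary, it is $\mathsf{PSPACE}$-complete to decide whether $M_{\bxi,\lambda}^\g\neq0$. Consequently the multiplicities $[M_{\bxi,\lambda}:V(\nu)]$ admit no positive rule unless $\mathsf{NP}=\mathsf{PSPACE}$, and no signed rule unless $\mathsf{PP}=\mathsf{PSPACE}$.
\end{thm}

We have not tried to minimize the ranks. The theorems say nothing about constant tuples, and we do not claim that the modules we construct are graded limits.

\subsection{}
The link between current algebras and invariant theory is an exact formula. For $\Gamma$ as above and $n\geq k+1$, define $\bxi^\Gamma$ by
$$\xi^\Gamma_{i,j}=\begin{cases}j-i+1,&\text{if $0\leq i<j\leq k$ and $(i,j)\notin\Gamma$,}\\ j-i,&\text{otherwise.}\end{cases}$$

\begin{thm}\label{roots}
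Let $\kappa$ be a partition with at most $k$ parts, let $\eta\in\Z^k_+$ with $|\eta|=|\kappa|$, and let $\ell\geq\kappa_1,\eta_1,\dots,\eta_k$. Put $D=\binom{k+2}2$ and
\begin{align*}
\lambda&=\ell\,(k+1,k,\dots,1,0,\dots,0)-(0,\eta_1,\dots,\eta_k,0,\dots,0),\\
\nu&=(\ell^{D-k},\ell-\kappa_k,\dots,\ell-\kappa_1).
\end{align*}
If $n\geq k+1$ and $\nu$ has at most $n+1$ non-zero parts, then
$$[M_{\bxi^\Gamma,\lambda}:V(\nu)]_q=m_\Gamma(\kappa,\eta)\,q^p,\qquad p=\ell\binom{k+2}3-\sum_{j=1}^k(k-j)\eta_j.$$
\end{thm}

\begin{example}
Take $k=2$, $n=5$, $\ell=1$, $\kappa=(1)$ and $\eta=(0,1)$. Then $\lambda=(3,2)$, $\nu=(1^5)$ and $p=4$. If $\Gamma$ is empty, the module is the local Weyl module, and the theorem gives the Kostka--Foulkes polynomial $K_{(5),(2,2,1)}(q)=q^4$. If $\Gamma=\{(1,2)\}$, the multiplicity is zero because $E_{12}e_2\neq0$.
\end{example}

\subsection{}
Finally, consider the group
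$$U_r=\left\{\begin{pmatrix}1_r&u\\0&1_r\end{pmatrix}:\ u\in\Mat_{r\times r},\ u_{11}=\dots=u_{rr}=0\right\}\subseteq SL_{2r}.$$
It is commutative, unipotent and normalized by the diagonal torus.

\begin{thm}\label{PP}
Let $r\geq8$ and let $SL_{2r}$ act on $\Mat_{(r+1)\times2r}$ by right multiplication. The algebra of $U_r$-invariant polynomials is not finitely generated. In particular, the Popov--Pommerening conjecture is false for $SL_{16}$.
\end{thm}

\section{Truncated modules and root vectors}\label{s4}

\subsection{}\label{dual}
Fix $N\geq1$ with $N\geq\xi_{i,j}$ for all $i<j$, and put $\mathcal O=\C[t]/(t^N)$. Let $\mathcal E$ have a basis $e_{j,a}$ with $0\leq j\leq n$ and $0\leq a<N$, where $e_{j,a}$ has weight $\epsilon_j$ and degree $a$. It is a $\mathfrak{gl}_{n+1}(\mathcal O)$-module via
$$(E_{ij}\otimes t^s)\,e_{j',a}=\delta_{jj'}\,e_{i,a-s},$$
where vectors with a negative second index are zero. Let $\mathfrak q$ be the span of the $E_{ij}\otimes t^s$ such that $i<j$, or $i=j$ and $s\geq1$, or $i>j$ and $s\geq\xi_{j,i}$.

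\begin{prop}
Let $\lambda,\nu$ be partitions of the same size with at most $n+1$ parts. The coefficient of $q^p$ in $[M_{\bxi,\lambda}:V(\nu)]_q$ is the dimension of the space of vectors in $\Sch_\nu(\mathcal E)$ which have weight $\lambda$ and degree $p$ and are annihilated by $\mathfrak q$.
\end{prop}

\begin{proof}
Extend $M=M_{\bxi,\lambda}$ to $\mathfrak{gl}_{n+1}[t]$ by letting $1\otimes t^s$ act as $\delta_{s,0}|\lambda|$. Commuting the defining relations with $h\otimes t$ shows that $\mathfrak qv=0$. Hence the ideal $\mathfrak{gl}_{n+1}\otimes t^N\C[t]$ annihilates $v$, and so it annihilates $M$. Since $M$ is finite-dimensional and graded with integral weights, it is a rational module for $G=GL_{n+1}(\mathcal O)$.

Let $\mathcal F\subseteq\C[G]$ be the space of functions which, under right translation, have weight $\lambda$ and are annihilated by $\mathfrak q$. Sending $\varphi\in M^*$ to the function $z\mapsto\varphi(zv)$ gives an injection $M^*\to\mathcal F$. It is compatible with the gradings and with the left action of $GL_{n+1}$. It is also onto. Indeed, any $f\in\mathcal F$ generates a finite-dimensional module, so it satisfies all the defining relations of $M$. This gives a homomorphism $\theta:M\to\C[G]$ with $\theta(v)=f$, and $\varphi(m)=\theta(m)(1)$ is a preimage of $f$.

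We claim that every $f\in\mathcal F$ is a polynomial on $\Mat_{n+1}(\mathcal O)$. Let $\Delta(z)=\det z(0)$, an irreducible polynomial, and write $f=F/\Delta^s$ with $F$ a polynomial and $s\geq0$ minimal. Then
$$F(zb)=\prod_ib_{ii}(0)^{\lambda_i+s}\,F(z)$$
for invertible upper triangular $b$ over $\mathcal O$, and by continuity for all upper triangular $b$. Suppose that $s>0$. Then $F$ vanishes at $zb$ whenever $b_{nn}(0)=0$. A matrix with $\Delta=0$ whose first $n$ columns are independent modulo $t$ is of this form: complete these columns to an invertible matrix $z$. Such matrices are dense in $\{\Delta=0\}$, so $\Delta$ divides $F$. This contradicts minimality and proves the claim.

Right translation acts on the coefficients of the entries of one row as on $\mathcal E$. The Cauchy formula therefore gives
$$\C[\Mat_{n+1}(\mathcal O)]=\Sym\big((\C^{n+1})^*\otimes\mathcal E\big)=\bigoplus_\nu V(\nu)^*\otimes\Sch_\nu(\mathcal E),$$
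and the proposition follows.
\end{proof}

\subsection{}\label{kill}
We shall apply the following observation twice.

\begin{lem}
Let $F=F'\oplus F''$ be a vector space and let $\mathcal X$ be a set of endomorphisms of $F$ which map $F'$ into $F''$. Let $F_0\subseteq F'$ be their common kernel on $F'$. A vector $w\in\Sch_\nu(F')$ is annihilated by $\mathcal X$ if and only if $w\in\Sch_\nu(F_0)$.
\end{lem}

\begin{proof}
Realize $\Sch_\nu$ as the image of an idempotent of the symmetric group algebra on the $|\nu|$-th tensor power. For $X\in\mathcal X$, the terms of $Xw$ coming from different tensor positions lie in different direct summands of $(F'\oplus F'')^{\otimes|\nu|}$. So $Xw=0$ if and only if each term vanishes. This holds for all $X$ exactly when $w\in F_0^{\otimes|\nu|}$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{roots}]
The inequalities $0\leq\eta_j\leq\ell$ show that $\lambda$ is a partition, and $|\lambda|=\ell D-|\eta|=|\nu|$. We determine the vectors $w\in\Sch_\nu(\mathcal E)$ of weight $\lambda$ with $\mathfrak qw=0$. Note that $N\geq\xi^\Gamma_{0,k}=k+1$. Every spanning element $E_{ij}\otimes t^s$ of $\mathfrak q$ satisfies $s\geq i-j$. Hence $\mathfrak q$ preserves
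$$\mathcal E'=\operatorname{span}\{e_{j,a}:\ j+a\leq k\},$$
and it acts there with trace zero. This space has dimension $D$. Its determinant has weight $(k+1,k,\dots,1,0,\dots,0)$ and degree $\binom{k+2}3$.

Since $\lambda_j=0$ for $j>k$, the vector $w$ involves only the $e_{j,a}$ with $j\leq k$. The elements $E_{k+1,j}\otimes t^{k+1-j}$, for $0\leq j\leq k$, lie in $\mathfrak q$, and their common kernel on the span of these basis vectors is $\mathcal E'$. Lemma~\ref{kill} gives $w\in\Sch_\nu(\mathcal E')$.

The partitions $\nu$ and $\kappa$ are complementary in a $D\times\ell$ rectangle, so
$$\Sch_\nu(\mathcal E')\cong(\det\mathcal E')^{\otimes\ell}\otimes\Sch_\kappa(\mathcal E'^*).$$
Thus $w$ corresponds to a vector $w'\in\Sch_\kappa(\mathcal E'^*)$ of weight $-(0,\eta_1,\dots,\eta_k,0,\dots,0)$ with $\mathfrak qw'=0$. It involves only the dual vectors $e^*_{j,a}$ with $j\geq1$. For $1\leq j\leq k$ the element $E_{j0}\otimes t^{j+1}$ lies in $\mathfrak q$. It sends $e^*_{j,a}$ to $-e^*_{0,a+j+1}$ if $a<k-j$, and it annihilates the other dual vectors. By Lemma~\ref{kill} again, $w'\in\Sch_\kappa(F_0)$, where $F_0$ has the basis $f_j=e^*_{j,k-j}$, $1\leq j\leq k$.

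Finally, $E_{ji}\otimes t^s$ sends $f_j$ to $-e^*_{i,k-j+s}$, which is zero unless $s\leq j-i$. For a spanning element of $\mathfrak q$ and $j\leq k$, this inequality holds exactly when $(i,j)\in\Gamma$ and $s=j-i$. In that case the element acts on $F_0\cong\C^k$ as $-E_{ij}$. So the possible $w'$ are precisely the $\Gamma$-invariant vectors of weight $\eta$ in $\Sch_\kappa(\C^k)$. Since $f_j$ has degree $-(k-j)$, all the corresponding $w$ have degree $p$. Now apply Proposition~\ref{dual}.
\end{proof}

\section{The Popov--Pommerening conjecture}\label{s5}

\subsection{}\label{fibre}
Fix $3\leq c<r$. Write $Z=(B\,|\,A)\in\Mat_{(r+1)\times2r}$ with two blocks of $r$ columns. Then $U=U_r$ fixes $B$ and acts by $A\mapsto A+Bu$. The group
$$K=\left\{\begin{pmatrix}1_c&0\\ *&g\end{pmatrix}:\ g\in SL_{r+1-c}\right\}\subseteq SL_{r+1}$$
acts by left multiplication. Let $Y$ consist of the first $c$ rows of $B$. The algebra $\mathcal A=\Q[Z]^{K\times U}$ contains $\Q[Y]$. Choose a very general complex matrix $Y_0$ of size $c\times r$, whose entries are in particular algebraically independent over $\Q$. Evaluation at $Y_0$ makes $\C$ a flat $\Q[Y]$-algebra.

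\begin{prop}
The algebra $\mathcal A\otimes_{\Q[Y]}\C$ is isomorphic to the Nagata ring of the columns of $Y_0$. The degree in the $s$-th column of $A$ corresponds to $d_s$, and the degree in the last row of $Z$ corresponds to $|\bd|-e$.
\end{prop}

\begin{proof}
The algebra $\mathcal A$ is the common kernel of finitely many $\Q[Y]$-linear derivations. By flatness, $\mathcal A\otimes_{\Q[Y]}\C$ is the algebra of $K\times U$-invariants on $\mathcal M\times\Mat_{(r+1)\times r}$, where $\mathcal M$ is the affine space of matrices $B$ with $Y=Y_0$.

Let $O\subseteq\mathcal M$ be the set of matrices of rank $r$. Modulo the row space of $Y_0$, the remaining rows of $B$ form a matrix of size $(r+1-c)\times(r-c)$, and $O$ is the locus where this matrix has full rank. So the complement of $O$ has codimension two, and we may replace $\mathcal M$ by $O$.

Choose $T\in GL_r$ whose first $c$ rows are $Y_0$, and put $B_0=\binom T0$. For $B\in O$, the matrix $BT^{-1}$ has rank $r$ and its first $c$ rows are $(1_c\,|\,0)$. We can therefore append a column to obtain $g\in K$, and then $gB_0=B$. Hence $O$ is a single $K$-orbit. The stabilizer of $B_0$ is
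$$K_0=\left\{\begin{pmatrix}1_r&T\theta\\0&1\end{pmatrix}:\ \theta\in\C^r,\ Y_0\theta=0\right\}.$$
Restriction to $B=B_0$ thus identifies our algebra with $\C[A]^{K_0\times U}$.

Write $A=\binom{TM}{x}$, with $M\in\Mat_{r\times r}$ and $x$ a row. The group $U$ acts by $M\mapsto M+u$. Its invariants are the polynomials in $x_s$ and $y_s=M_{ss}$. The group $K_0$ acts by $M\mapsto M+\theta x$, that is, by $y_s\mapsto y_s+\theta_sx_s$ with $Y_0\theta=0$. This is Nagata's action. Scaling a column of $A$ or the last row of $Z$ preserves the condition $B=B_0$, which gives the statement on degrees.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{PP}]
Take $c=4$ and suppose that $\C[Z]^U$ is finitely generated. It carries a rational action of $SL_{r+1}$. The group $K$ is the semidirect product of $SL_{r+1-c}$ with the unipotent radical of a parabolic subgroup of $SL_{r+1}$. Taking invariants under such a radical preserves finite generation \cite{Gr83}, and so does taking invariants under a reductive group. Hence $\C[Z]^{K\times U}=\mathcal A\otimes_\Q\C$ is finitely generated, and so is $\mathcal A$. By Proposition~\ref{fibre}, the Nagata ring of $r\geq8$ very general points of $\mathbb P^3$ is finitely generated. This contradicts Theorem~\ref{known}(1).
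\end{proof}

\subsection{}\label{cone}
The same construction gives the first part of Theorem~\ref{nopoly}.

\begin{lem}
The closed convex cone generated by the support of a piecewise quasi-polynomial function is polyhedral.
\end{lem}

\begin{proof}
By Gordan's lemma the domain is a finite union of sets $b+\Z_+v_1+\dots+\Z_+v_m$, on each of which the function is a polynomial $g(n_1,\dots,n_m)$ in the coefficients. It suffices to treat one such set with $g\neq0$. If $g(\mathbf n)\neq0$, then $g$ remains non-zero when the $i$-th entry of $\mathbf n$ is replaced by any large integer. So every $v_i$ lies in the closed cone. By Dickson's lemma the set $\{\mathbf n\in\Z_+^m:g(\mathbf n)\neq0\}$ has finitely many minimal elements. The corresponding points and the $v_i$ generate the cone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nopoly}(1)]
Take $r=9$, $c=3$ and $k=18$, so that $D=190\leq n+1$. Let $\Gamma=\{(i,9+j):1\leq i,j\leq9,\ i\neq j\}$, which is the set of roots of $U_9$. Suppose that the multiplicities for $\bxi^\Gamma$ are piecewise quasi-polynomial. By Theorem~\ref{roots} with $\ell=|\kappa|$, the same is true of $m_\Gamma(\kappa,\eta)$ on the set of pairs with
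$$\kappa_4=\dots=\kappa_{10},\qquad \kappa_{11}=0,\qquad |\eta|=|\kappa|.$$
Let $\Sigma$ be the support of this restricted function. By the lemma it generates a polyhedral closed cone.

The Cauchy formula gives
$$\mathcal A\otimes_\Q\C=\bigoplus_\kappa\Sch_\kappa(\C^{10})^K\otimes\Sch_\kappa(\C^{18})^U.$$
The invariants of the unipotent radical of $K$ in the first factor form the $GL_3\times GL_7$-module of highest weight $\kappa$. So the first factor is non-zero exactly when $\kappa_4=\dots=\kappa_{10}$, and then the summand has degree $\kappa_{10}$ in the last row of $Z$. Since $\mathcal A$ is torsion-free over $\Q[Y]$, a component of $\mathcal A$ for the gradings of Proposition~\ref{fibre} is non-zero if and only if its base change is. By \eqref{cox}, the linear map
$$(\kappa,\eta)\mapsto(\bd,e),\qquad d_s=\eta_{9+s},\quad e=|\bd|-\kappa_{10},$$
therefore sends $\Sigma$ onto the set of effective classes on the blow-up of nine very general points of $\mathbb P^2$. It follows that the closed effective cone of this surface is polyhedral. But every $(-1)$-curve spans an extremal ray of that cone, which contradicts Theorem~\ref{known}(2).
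\end{proof}

\section{Proof of the main theorem}\label{s6}

In Section~\ref{s5} a vector group appeared as the stabilizer of a point depending on parameters. For an exact formula we need a stabilizer without parameters. We first encode $S$ by a bipartite graph. We then recover its invariants from those of the graph, and finally place these inside a single Schur module.

\subsection{}\label{graph}
There is a finite set $T\supseteq\bigsqcup_aJ_a\times I_a$, with subsets $T_1,\dots,T_g$ whose indicator functions are linearly independent, such that $S$ is the coordinate projection of
\begin{equation}\label{zeroone}
\Big\{\theta\in\C^T:\ \sum_{\tau\in T_b}\theta_\tau=0\ \text{ for }1\leq b\leq g\Big\}.
\end{equation}
To see this, choose integer matrices spanning $S$ and introduce an unknown coefficient for each. This presents $S$ as a projection of the solution space of a homogeneous integer system. New unknowns subject to $\theta+\theta'=0$ and $\theta'+\theta''=0$ provide copies of $-\theta$ and $\theta$. With enough copies, every equation can be rewritten with coefficients $0$ and $1$. Then discard the redundant equations.

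We now define a bipartite graph with a set $J$ of \emph{rows} and a set $I$ of \emph{columns}:
$$J=T\sqcup\bigsqcup_aJ_a,\qquad I=\{h\}\sqcup\bigsqcup_{b\in\mathcal B}K_b,\qquad\mathcal B=\{1,\dots,g\}\sqcup\bigsqcup_aI_a.$$
The sets $K_b$ and the edges are as follows.
\begin{enumerate}
\item The column $h$ is joined to all rows in $T$.
\item For $1\leq b\leq g$, let $K_b=\{c_b,z_b\}$. The column $c_b$ is joined to the rows in $T_b$.
\item For $i\in I_a$, let $K_i=\{i,z_i\}\cup\{c_{ji}:j\in J_a\}$. The column $i$ is joined to the rows in $J_a$. The column $c_{ji}$ is joined to the two rows $j\in J_a$ and $(j,i)\in T$.
\item For every $b\in\mathcal B$, the column $z_b$ is joined to each row that is not joined to another column of $K_b$.
\end{enumerate}
Let $\Gamma_0\subseteq J\times I$ be the set of edges and let $C$ be the set of all columns $c_b$ and $c_{ji}$. We view $u\in\C^{\Gamma_0}$ as a matrix supported on $\Gamma_0$. Define $\phi:\C^{\Gamma_0}\to\C^C\oplus\C^{J\times\mathcal B}$ by
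$$\phi_c(u)=\sum_{s\in J}u_{sc},\qquad\phi_{s,b}(u)=u_{sh}+\sum_{i\in K_b}u_{si}.$$

\begin{lem}
The map $\phi$ is surjective. The projection of $\ker\phi$ to the entries $u_{ji}$ with $(j,i)\in\bigsqcup_aJ_a\times I_a$ is $S$.
\end{lem}

\begin{proof}
We solve $\phi(u)=w$, treating $\theta_\tau=u_{\tau h}$ as parameters. A row $\tau\in T$ is joined to exactly one column of each $K_b$. The equation $(\tau,b)$ says that the corresponding entry is $w_{\tau,b}-\theta_\tau$. The equation of the column $c_{ji}$ then determines $u_{j,c_{ji}}$. For $j\in J_a$, the equation $(j,b)$ determines $u_{jb}$ if $b\in I_a$, and $u_{j,z_b}$ otherwise.

All entries are now determined by $\theta$ and $w$. The only equations left are those of the columns $c_b$, which prescribe the sums $\sum_{\tau\in T_b}\theta_\tau$. They can be solved by linear independence. For $w=0$ they are the equations \eqref{zeroone}, and the elimination gives $u_{ji}=-\theta_{(j,i)}$.
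\end{proof}

\subsection{}\label{local}
Let $W$ have a basis indexed by $J\sqcup I$, ordered so that rows precede columns. Let $W_0$, $W_a$ $(1\leq a\leq r)$ and $W^b$ $(b\in\mathcal B)$ be the coordinate subspaces indexed by
$$J\cup C,\qquad J_a\cup I_a,\qquad J\cup K_b\cup\{h\},$$
respectively. They are stable under the $E_{si}$ with $(s,i)\in\Gamma_0$. Consider the polynomial ring
$$\mathcal R=\Sym(W_0)\otimes\bigotimes_a\Sym(W_a)\otimes\bigotimes_b\Sym\big((W^b)^*\big).$$
Denote the standard generators of the three kinds of factors by $Y_p$, by $x_j$ and $y_i$, and by $X^b_p$. An element $u\in\C^{\Gamma_0}$ acts by the derivation with
$$u\cdot Y_c=\sum_su_{sc}Y_s,\qquad u\cdot y_i=\sum_ju_{ji}x_j,\qquad u\cdot X^b_s=-\sum_{i\in K_b\cup\{h\}}u_{si}X^b_i$$
for $c\in C$ and $s\in J$. It annihilates the other generators.

Grade $\mathcal R$ by the torus weight and by the degree in each tensor factor:
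$$\deg Y_p=\epsilon_p+\delta_0,\quad\deg x_j=\epsilon_j+\delta_a,\quad\deg y_i=\epsilon_i+\delta_a,\quad\deg X^b_p=-\epsilon_p+\delta^b,$$
where $j\in J_a$, $i\in I_a$, and all the symbols $\epsilon$ and $\delta$ are independent. Put
\begin{gather*}
\Pi=\prod_{s\in J}Y_s\ \prod_{b\in\mathcal B}\ \prod_{i\in K_b\cup\{h\}}X^b_i,\\
\omega(\bd,e)=|\bd|\deg\Pi+\sum_ad_a(\delta_a-\delta_0)+e(\epsilon_h+\delta_0).
\end{gather*}

\begin{prop}
For $(\bd,e)$ as in \eqref{range}, the component of $\mathcal R$ of degree $\omega(\bd,e)$ is non-zero, and its $\Gamma_0$-invariant subspace has dimension $h_S(\bd,e)$.
\end{prop}

\begin{proof}
Let $L$ be the ring of Laurent polynomials in the variables dividing $\Pi$. Put $X_h=1$ and $X_i=X^b_i/X^b_h$ for $i\in K_b$. Then $\mathcal R[\Pi^{-1}]$ is the polynomial ring over $L$ in the variables
$$\hat x_j=x_j/Y_j,\qquad\hat y_i=X_iy_i,\qquad w_c=X_cY_c,\qquad w_{s,b}=-Y_sX^b_s/X^b_h.$$
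For $v\in\C^{\Gamma_0}$ let $\partial_v$ be the $L$-linear derivation with
$$\partial_v\hat x_j=0,\qquad\partial_v\hat y_i=\sum_jv_{ji}\hat x_j,\qquad\partial_vw=\phi(v).$$
The formulas above show that $E_{si}$ acts as $Y_sX_i\,\partial_{E_{si}}$. Since $Y_sX_i$ is a unit, the $\Gamma_0$-invariants are the common kernel of the $\partial_v$.

By Lemma~\ref{graph} we can choose a linear right inverse $\psi$ of $\phi$. Replace $\hat y_i$ by
$$\tilde y_i=\hat y_i-\sum_j\psi(w)_{ji}\,\hat x_j.$$
For $v$ in the image of $\psi$, the derivation $\partial_v$ annihilates $\hat x$ and $\tilde y$, and these derivations give all partial derivatives in $w$. For $v\in\ker\phi$, it annihilates $w$ and sends $\tilde y_i$ to $\sum_jv_{ji}\hat x_j$. By the second part of Lemma~\ref{graph}, the ring of invariants of $\mathcal R[\Pi^{-1}]$ is
$$L\otimes\C[\hat x,\tilde y]^S.$$

All the $w_c$ and $w_{s,b}$ have degree $\epsilon_h+\delta_0$. Hence
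$$\deg\hat x_j=\delta_a-\delta_0,\qquad\deg\tilde y_i=\epsilon_h+\delta_a\qquad(j\in J_a,\ i\in I_a).$$
The degrees of the variables dividing $\Pi$, the elements $\delta_a-\delta_0$ and the element $\epsilon_h+\delta_0$ are linearly independent. This is seen by inspecting, in order, the coefficients of $\epsilon_s$ $(s\in J)$, $\epsilon_i$ $(i\in I\setminus\{h\})$, $\delta^b$, $\delta_a$ and $\delta_0$. So the invariants of degree $\omega(\bd,e)$ in $\mathcal R[\Pi^{-1}]$ are exactly the elements $\Pi^{|\bd|}f(\hat x,\tilde y)$ with $f\in\C[x,y]^S$ of degree $(\bd,e)$.

Finally, $\Pi\hat x_j$ and $\Pi\tilde y_i$ lie in $\mathcal R$. Hence $\Pi^{|\bd|}f(\hat x,\tilde y)\in\mathcal R$ for every polynomial $f$ of degree $(\bd,e)$, invariant or not. Both assertions follow.
\end{proof}

\subsection{}\label{grass}
In this subsection $W$ is any space with an ordered basis and $\Gamma_0$ is any set of increasing pairs of indices. Let $W_1,\dots,W_m$ be coordinate subspaces stable under the corresponding matrix units. Choose positive integers $f_c\in\{1,\dim W_c-1\}$ and put $f=\sum f_c$ and $k=f+\dim W$.

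\begin{prop}
There is a set $\Gamma$ of increasing pairs in $\{1,\dots,k\}$ with the following property. Let $n_1,\dots,n_m\in\Z_+$ and let $\zeta$ be a weight of $\bigotimes_c\Sym^{n_c}(\bigwedge^{f_c}W_c)$. Put
$$\ell=\sum_cn_c,\qquad\eta=\big((\ell-n_1)^{f_1},\dots,(\ell-n_m)^{f_m},\zeta\big).$$
Then $\eta$ is a weight of $\Sch_{(\ell^f)}(\C^k)$, and the $\Gamma_0$-invariants of weight $\zeta$ in the tensor product have dimension $m_\Gamma((\ell^f),\eta)$.
\end{prop}

\begin{proof}
List the indices of $\C^k$ as $F_1,\dots,F_m$, with $|F_c|=f_c$, followed by the indices of $W$. Let $\Gamma$ consist of
\begin{enumerate}
\item the pairs $(i,p)$ with $i\in F_c$ and $p$ an index of $W$ but not of $W_c$;
\item the increasing pairs inside each $F_c$;
\item the pairs in $\Gamma_0$.
\end{enumerate}
Realize $\Sch_{(\ell^f)}(\C^k)$ as the span of the products of $\ell$ maximal minors of a generic $f\times k$ matrix. The restriction $\varphi\mapsto\bar\varphi(X)=\varphi(1_f\,|\,X)$ is injective. Its image is spanned by the products of $\ell$ minors of $X$ of arbitrary sizes, the empty minor being $1$. A block upper triangular matrix $\left(\begin{smallmatrix}g&\beta\\0&g'\end{smallmatrix}\right)$ transforms $\bar\varphi(X)$ into
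$$\det(g)^\ell\,\bar\varphi\big(g^{-1}(\beta+Xg')\big).$$

Invariance under the pairs (1) therefore means that $\bar\varphi$ depends only on the blocks $X_c$, where $X_c$ has rows $F_c$ and columns indexed by $W_c$. The first $f$ entries of $\eta$ say that $\bar\varphi$ has degree $n_c$ in every row of $X_c$. For such a polynomial, invariance under the pairs (2) is equivalent to invariance under $\prod_cSL_{f_c}$, because a highest weight vector of weight zero is invariant. By the first fundamental theorem for $SL_{f_c}$, these conditions say that $\bar\varphi$ is a polynomial in the maximal minors of the blocks, of degree $n_c$ in those of $X_c$.

Conversely, every such polynomial lies in the image of the restriction, since $\ell=\sum n_c$. By the choice of $f_c$ the maximal minors of $X_c$ are algebraically independent. So these polynomials form a copy of $\bigotimes_c\Sym^{n_c}(\bigwedge^{f_c}W_c)$, compatibly with the torus of $W$ and with the pairs (3). The proposition follows.
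\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{univ}]
Apply Proposition~\ref{grass} to the subspaces of Section~\ref{local}. Use the first exterior power for $W_0$ and the $W_a$, and the exterior power of degree $\dim W^b-1$ for $W^b$. The latter is $(W^b)^*\otimes\det W^b$, and the twist by the determinant changes the torus weight by a linear function of the degree. By Proposition~\ref{local} we obtain $k$, $f$, $\Gamma$ and linear functions $\ell,\eta$ of $(\bd,e)$ such that
$$h_S(\bd,e)=m_\Gamma((\ell^f),\eta)$$
on the range \eqref{range}. On this range $\eta$ is a weight of $\Sch_{(\ell^f)}(\C^k)$, so $|\eta|=\ell f$ and $0\leq\eta_j\leq\ell$.

Now apply Theorem~\ref{roots} with $\kappa=(\ell^f)$ and $n+1=D-f$. We have $n\geq k+1$ because $f<k$. The partition $\nu=(\ell^{n+1})$ gives the trivial $\g$-module, and $\lambda$ and $p$ are linear in $(\bd,e)$. Every step of the construction is explicit and enlarges the data polynomially, which proves the last assertion.
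\end{proof}

\section{Growth and complexity of the multiplicities}\label{s7}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{nopoly}(2)]
Blow up eight rational points of $\mathbb P^2$ in general position. The result is a del Pezzo surface of degree one, so all members of its anticanonical pencil are reduced and irreducible. The base point of the pencil is rational. It does not lie on an exceptional curve, since otherwise some member would contain that curve. Blowing it up gives the blow-up $X$ of nine distinct rational points $p_1,\dots,p_9$. This surface is fibred over $\mathbb P^1$, with reduced irreducible fibres of class $F=-K_X$.

We first show that
\begin{equation}\label{sections}
h^0(X,G)=\max\{0,(G^2+3)/2\}\qquad\text{whenever }G\cdot F=1.
\end{equation}
An effective divisor of degree one on $F$ is the sum of a section and $j\geq0$ fibres. A section has square $-1$ by adjunction, so this divisor has square $2j-1$. Now $G^2$ is odd, and we can write $G=G_0+jF$ with $G_0^2=-1$ and $j=(G^2+1)/2$. We have $\chi(G_0)=1$, and $h^2(G_0)=0$ because $(K_X-G_0)\cdot F<0$. So $G_0$ is effective, hence the class of a unique section. It follows that $|G|$ is empty for $j<0$, and that $|G|=G_0+|jF|$ has dimension $j$ for $j\geq0$. This proves \eqref{sections}.

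Let $S$ define the Nagata ring of these points, but regard all eighteen variables as a single block. By \eqref{cox},
$$h_S(6N+1,N)=\sum_{\mathbf m}h^0\Big(X,NH-\sum_sm_sE_s\Big),$$
where $\mathbf m\in\Z^9$ satisfies $\sum m_s=3N-1$. The conditions $m_s\leq N$ may be omitted, since they hold for all effective classes. Every class in the sum has degree one on $F$. Its square is $\frac{2N}3-\frac19-|\mathbf m'|^2$, where $\mathbf m'$ is the orthogonal projection of $\mathbf m$ to the hyperplane $\sum m_s=0$. The vectors $\mathbf m'$ run through a translate of the root lattice $A_8$, which has covolume $3$. With $R^2=\frac{2N}3+\frac{26}9$, equation \eqref{sections} gives
\begin{align*}
h_S(6N+1,N)&=\frac12\sum_{|\mathbf m'|\leq R}\big(R^2-|\mathbf m'|^2\big)\\
&\sim\frac16\int_{z\in\mathbb R^8,\ |z|\leq R}\big(R^2-|z|^2\big)\,dz=\frac{\pi^4R^{10}}{720}\sim\frac{2\pi^4}{10935}N^5.
\end{align*}
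Apply Theorem~\ref{univ} and take $\lambda=\lambda(1,0)$ and $\mu=\lambda(6,1)$.
\end{proof}

\subsection{}\label{machine}
A \emph{machine} on $r$ binary cells consists of a finite set $Q$ of states, a surjection $a:Q\to\{1,\dots,r\}$, and a partially defined map $(\sigma,\varepsilon)\mapsto(\sigma',\varepsilon')$ on $Q\times\{0,1\}$. In state $\sigma$ it reads the bit $\varepsilon$ in the cell $a(\sigma)$, replaces it by $\varepsilon'$, and passes to the state $\sigma'$. This defines a partial map on the set $Q\times\{0,1\}^r$ of configurations.

To a machine we attach one block of variables for each cell. The block $a$ consists of $x_{a,0},x_{a,1}$ and the $y_{\sigma,\varepsilon}$ with $a(\sigma)=a$. Let $S$ be spanned by the derivations $\partial_\rho$, $\rho\in Q$, given by
$$\partial_\rho\,y_{\sigma,\varepsilon}=\delta_{\rho,\sigma}\,x_{a(\sigma),\varepsilon}-\delta_{\rho,\sigma'}\,x_{a(\sigma),\varepsilon'}.$$
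The second term is omitted when the transition is undefined.

\begin{lem}
The number of cycles of the map on configurations is $h_S((1,\dots,1),1)$.
\end{lem}

\begin{proof}
The monomials of degree $((1,\dots,1),1)$ are
$$y_{\sigma,\beta_{a(\sigma)}}\prod_{a\neq a(\sigma)}x_{a,\beta_a},$$
one for each configuration $(\sigma,\beta)$. The map $f\mapsto(\partial_\rho f)_{\rho\in Q}$ takes values in a space with basis $(\rho,\prod_ax_{a,\beta_a})$, again indexed by configurations. In these bases it equals $1-\Theta$, where $\Theta$ sends a configuration to its successor, or to zero if there is none. A high power of $\Theta$ takes values in the span of the periodic configurations, which $\Theta$ permutes. So the sums over the cycles form a basis of $\ker(1-\Theta)$.
\end{proof}

\subsection{}
\begin{proof}[Proof of Theorem~\ref{pspace}]
Let a language in $\mathsf{PSPACE}$ be decided by a deterministic Turing machine in polynomial space, and fix an input. Consider pairs consisting of an encoded configuration and a binary counter of polynomial length, long enough to record the running time. Define a partial map $\Phi$ on these pairs as follows. An accepting configuration goes to the initial configuration with counter zero. A non-halting configuration goes to its successor with the counter increased by one, provided the counter is not maximal. In all other cases $\Phi$ is undefined. A cycle of $\Phi$ must reset the counter, so $\Phi$ has a cycle if and only if the input is accepted.

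The map $\Phi$ and its domain are computed by a Boolean circuit which can be constructed in polynomial time. Build a machine which evaluates this circuit gate by gate in auxiliary cells, stops if $\Phi$ is undefined, and otherwise copies the output to the input cells and returns to its first state. Idle states can be added to make $a$ surjective. Every infinite run passes repeatedly through the first state and performs one step of $\Phi$ between consecutive visits. So this machine has a cycle if and only if $\Phi$ does. By Lemma~\ref{machine} and Theorem~\ref{univ}, we can compute in polynomial time a triple $(n,\bxi,\lambda)$ in unary such that $M_{\bxi,\lambda}^\g\neq0$ if and only if the input is accepted. This proves hardness.

For membership, take $N=\max\{1,\xi_{i,j}\}$ in Section~\ref{dual}. The proof given there identifies the dual of $M_{\bxi,\lambda}^\g$ with a space of polynomials of degree $|\lambda|$ in $(n+1)^2N$ variables, cut out by polynomially many explicit linear differential equations. It is therefore the kernel of an integer matrix whose rows and columns are indexed by strings of polynomial length and whose entries are computable in polynomial time. The rank of an integer matrix can be computed in space polylogarithmic in the size of the matrix \cite{ABO,Bo77}. So the problem lies in $\mathsf{PSPACE}$.

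Finally, a positive rule would place non-vanishing in $\mathsf{NP}$. A signed rule for a function gives a signed rule for its square, and the positivity of a function with a signed rule is decidable in $\mathsf{PP}$. So a signed rule would place non-vanishing in $\mathsf{PP}$. Both classes are contained in $\mathsf{PSPACE}$, and the last assertion follows.
\end{proof}

\begin{rem}
The multiplicities in Theorems~\ref{univ} and~\ref{roots} are concentrated in one degree, which depends linearly on the data. Hence Theorems~\ref{nopoly} and~\ref{pspace} hold equally for the graded multiplicities $[M_{\bxi,\lambda}[p]:V(\nu)]$, with $p$ as an additional parameter. Sections~\ref{s6} and~\ref{s7} also show that the invariants of root vectors, measured by $m_\Gamma(\kappa,\eta)$, already exhibit the same irrational growth and the same hardness.
\end{rem}

\end{document}
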